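\documentclass{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage[a4paper,margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\DeclareMathOperator*{\argmin}{arg\,min}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\HH}{\mathcal H}
\newcommand{\FD}{\mathcal F_{\mathrm{FD}}}
\newcommand{\RS}{\mathcal F_{\mathrm{RS}}}
\newcommand{\CV}{\mathcal F_{\mathrm{CV}}}

\title{Estimating Production Frontiers and Detecting Their Changes\\ with Many Inputs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $n$ input-output pairs with $d\ge\log n$ inputs, a range in which the classical rates of frontier analysis are vacuous. For input and efficiency densities bounded above and below, we determine the minimax $L_1$ risk for the production frontier up to constants free of $d$. Under free disposal alone it is $\min\{1,\sqrt d/\log n\}$. If the technology is also convex, or has non-increasing returns to scale, and inputs are bounded away from zero, it is $1/\log(e+n/\log(2d))$. In the latter case the frontier can be estimated consistently exactly when $\log d=o(n)$, with no sparsity assumption. Changes in technology larger than a multiple of these rates can be detected, and localized at a dimension-free rate. The main step is to show that Boolean functions of $N$ bits with total influence at most $k$ have $\varepsilon$-entropy at most $e^{Ck/\varepsilon}\log(2N)$. This also removes the logarithm from the exponent in the Bshouty--Tamon sample size for learning monotone functions.
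\end{abstract}

\section{Introduction}

A production frontier gives the largest output attainable from each combination of $d$ inputs. The standard nonparametric estimators are the free disposal hull (FDH) \cite{DST} and data envelopment analysis (DEA) \cite{BCC}. For fixed $d$ they attain the minimax $L_1$ rates, which are $n^{-1/(d+1)}$ under free disposal and $n^{-2/(d+2)}$ under convexity \cite{KST1,KST2}. These rates do not tend to zero once $d$ is of order $\log n$. This curse of dimensionality is a central difficulty in frontier analysis, and the usual response is to aggregate or discard inputs \cite{Wilson,CTZ}.

The same difficulty arises when technology changes over time. Gavioli-Akilagun, Chen and Ziegelmann \cite{GCZ} localize changes in a frontier at a nearly optimal rate, provided a change of size $\kappa$ at distance $\delta$ from its neighbours satisfies $\delta^{1/(d+1)}\kappa\gtrsim\log^{3/2}n$. With constants held fixed this requires $d\lesssim\log n/\log\log n$. They leave the high dimensional problem open, and suggest assuming that most inputs do not affect the frontier.

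In this work we show that the usual economic axioms already suffice, and we determine exactly what they yield. Under the density bounds of \cite{GCZ}, taken uniformly in $d$, a free disposal frontier can be estimated consistently if and only if $d=o(\log^2n)$. For a convex technology, or one with non-increasing returns to scale, the condition becomes $\log d=o(n)$. In each case we find the minimax rate for all $d\ge\log n$, with no logarithmic gap. We then obtain the localization rate of \cite{GCZ} for multiple changes in these dimensions. The results concern statistical accuracy only: our estimators use exhaustive search.

The main idea is as follows. After binary encoding, a production set becomes a Boolean function whose total influence is $O(\sqrt d)$ under free disposal and $O(1)$ under non-increasing returns. We therefore need to know how many bits approximately describe a Boolean function of influence $k$. Splitting its variables into two groups turns the function into a matrix. If every row can be described with $a$ bits and every column with $b$ bits, then about $ab$ bits describe the matrix. Hence the logarithm of the description length is nearly subadditive, while influence is additive, and repeated halving gives a description length $e^{O(k)}$. Two things could spoil this. Approximation errors could accumulate, which we prevent by treating all accuracies at once. The names of the relevant variables could be expensive, which we prevent by renaming them after every split.

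The closest earlier results come from learning theory. Bshouty and Tamon \cite{BT} learn monotone functions of $N$ bits from $\exp(O(\varepsilon^{-1}\sqrt N\log N))$ uniform examples, and Blais et al.\ \cite{BCOST} prove the lower bound $\exp(c\sqrt N/\varepsilon)$. Kunsch \cite{Kunsch} obtains analogous bounds on the solid cube, again with a logarithmic gap in the exponent. Functions of bounded influence are close to functions of few variables \cite{Friedgut,Austin,FV}; this fact is enough for consistency when $\log d=o(n)$, but not for the rate. At fixed accuracy, the theorem of Kelman et al.\ \cite{KKLMS} gives description length $e^{O(k\log k)}\log N$. The bound $e^{O(k)}\log N$ is known for DNF formulas of width $k$ \cite{LWZ}, and in general it is a consequence of the Fourier entropy--influence inequality conjectured by Friedgut and Kalai \cite{FK}. We prove the bound without that inequality, and we know of no earlier proof.

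Section~\ref{sec:setup} sets out the model and the entropy bound. Section~\ref{sec:single} treats a single frontier and Section~\ref{sec:multiple} treats multiple changes. The proofs are collected in the supplementary materials.

We write $\mes(\cdot)$ for Lebesgue measure, $\vee$ and $\wedge$ for maximum and minimum, and $\mathbf 1$ for an indicator. Inequalities between vectors are entry-wise. The letters $c,C$ denote positive constants which may change from line to line. They never depend on $n$ or $d$.

\section{Problem setup and preliminaries}\label{sec:setup}

\subsection{Problem setup}

We observe time-ordered pairs $(X_t,Y_t)$, $t=1,\dots,n$, with inputs in $\X=[1,2]^d$ and
\begin{equation}\label{eq:model}
Y_t=f_{(k)}(X_t)R_t\qquad\text{for }\eta_{k-1}<t\le\eta_k,\quad k=1,\dots,K+1 .
\end{equation}
The change points $0=\eta_0<\eta_1<\dots<\eta_{K+1}=n$ and the frontiers $f_{(1)}\le\dots\le f_{(K+1)}$ are unknown, and $R_t\in[0,1]$ is the efficiency score.

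\begin{assumption}\label{as:density}
The pairs $(X_t,R_t)$ are independent. For a known constant $M\ge1$, the density of $X_t$ on $\X$ and the conditional density of $R_t$ given $X_t$ on $[0,1]$ take values in $[1/M,M]$.
\end{assumption}

\begin{assumption}\label{as:class}
The frontiers belong to a class $\mathcal F$, which is one of the following classes of functions $f:\mathbb R_+^d\to\mathbb R_+$ with $1\le f\le2$ on $\X$:
\begin{enumerate}[(i)]
\item $\FD$ (free disposal): $f$ is non-decreasing;
\item $\RS$ (non-increasing returns to scale): $f$ is non-decreasing and $f(\lambda x)\le\lambda f(x)$ for $\lambda\ge1$;
\item $\CV$ (convex technology): $f$ is non-decreasing and concave.
\end{enumerate}
\end{assumption}

Since $f(0)\ge0$, we have $\CV\subset\RS\subset\FD$. Integrals and $L_1$ norms of frontiers are taken over $\X$. Assumption~\ref{as:density} is the density assumption of \cite{GCZ} with constants free of $d$. It lets the input and efficiency distributions vary arbitrarily over time. It does limit the dependence between inputs, and some such limit is needed: free disposal says nothing about inputs that are mutually incomparable.

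\subsection{Revisiting the FDH and DEA estimators}

The FDH estimator, and the DEA estimator of \cite{BCC}, assign positive output to $x$ only if $x$ dominates a convex combination of the observed inputs. In that case some $t$ satisfies $\sum_i\mathbf 1_{\{x_i\le5/4\}}(X_{t,i}-x_i)\le0$. If $x$ and $X_t$ are independent and uniform on $\X$, the summands are independent, lie in $[-1/4,1]$ and have mean $3/32$. By Hoeffding's inequality both estimators therefore vanish outside a set of expected measure at most $ne^{-d/100}$. They are inconsistent for every frontier once $d\ge200\log n$.

\subsection{The entropy of classes of frontiers}

For $g:\{0,1\}^N\to[0,1]$ the total influence is
\[
V(g)=\sum_{i=1}^N\E\,|g(x)-g(x^{\oplus i})|,
\]
where $x$ is uniform and $x^{\oplus i}$ is $x$ with its $i$-th bit flipped. All our upper bounds rest on the next theorem.

\begin{theorem}\label{thm:entropy}
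Let $k\ge1$ and $0<\varepsilon\le1$. Let $\mathcal P$ be a set of functions $\{0,1\}^N\to\{0,1\}$ of total influence at most $k$, any two of which differ on at least a fraction $\varepsilon$ of the cube. Then, with $C$ absolute,
\[
\log|\mathcal P|\le e^{Ck/\varepsilon}\log(2N).
\]
\end{theorem}

A monotone Boolean function has $V\le\sqrt N$ \cite[Chapter 2]{OD}. Choosing the best fitting member of a net therefore learns it to accuracy $\varepsilon$ from $\exp(C\sqrt N/\varepsilon)$ uniform examples, which matches the lower bound of \cite{BCOST}. For frontiers we obtain the following.

\begin{corollary}\label{cor:nets}
For $0<\varepsilon\le1$, the class $\FD$ has an $\varepsilon$-net in $L_1$ of log-cardinality at most $e^{C\sqrt d/\varepsilon}$. The classes $\RS$ and $\CV$ have $\varepsilon$-nets of log-cardinality at most $e^{C/\varepsilon}\log(2d)$.
\end{corollary}

\section{Estimating a single frontier}\label{sec:single}

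\subsection{Methodology}

For each $m\ge1$, choose $\varepsilon\in\{1,1/2,1/3,\dots\}$ and an $\varepsilon$-net $\mathcal N_m\subset\mathcal F$ so as to minimize $\varepsilon+m^{-1}\log|\mathcal N_m|$. For a set $J$ of $m$ time points put
\begin{equation}\label{eq:estimator}
\hat f_J=\argmin_{g\in\mathcal N_m}\Big\{\int g+\frac{8M^2}{m}\sum_{t\in J}\mathbf 1_{\{Y_t>g(X_t)\}}\Big\}.
\end{equation}
This is an excess mass criterion in the sense of \cite{Hartigan}. Like FDH and DEA it looks for a low frontier covering the data, but it searches only a net and tolerates some uncovered observations.

\subsection{Theory}

Define
\[
r(m)=1\wedge\frac{\sqrt d}{\log(e+m)}\quad\text{for }\FD,\qquad
r(m)=\frac1{\log\big(e+m/\log(2d)\big)}\quad\text{for }\RS\text{ and }\CV .
\]

\begin{theorem}\label{thm:estimation}
Grant Assumptions~\ref{as:density} and~\ref{as:class}, and suppose the $m$ observations indexed by $J$ share the frontier $f$. There is a constant $C_1$, depending only on $M$, such that for all $m,d\ge1$ and $\zeta>0$,
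\[
\PP\Big(\|\hat f_J-f\|_1>C_1\{r(m)+\zeta/m\}\Big)\le2e^{-\zeta}.
\]
In particular $\E\|\hat f_J-f\|_1\le Cr(m)$, with $C$ depending only on $M$.
\end{theorem}

No estimator does better when the inputs are many.

\begin{proposition}\label{prop:estimation}
Let $K=0$, and let the inputs and efficiency scores be independent and uniform. There are absolute constants $c,n_0>0$ such that for each of the three classes, all $n\ge n_0$ and all $d\ge\log n$,
\[
\inf_{\hat f}\sup_{f\in\mathcal F}\E\|\hat f-f\|_1\ge c\,r(n).
\]
\end{proposition}

Thus $r(n)$ is the minimax rate throughout $d\ge\log n$. Under non-increasing returns it is of order $1/\log n$ for every $d$ between $\log n$ and $e^{\sqrt n}$, so additional inputs cost nothing in this range. Moreover, convexity gives no improvement over the restriction on returns to scale which it implies.

\section{Detecting multiple changes}\label{sec:multiple}

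\subsection{Methodology}

We measure the $k$-th change by the volume it adds to the production set, $\kappa_k=\int(f_{(k+1)}-f_{(k)})$. This covers both the global and the local changes of \cite{GCZ}, and the region in which a local change occurs may have any shape. Put $\rho_m=C_1\{r(m)+4\log(n)/m\}$, and call a pair of positive integers $(\tau,m)$ with $m\le\tau\le n-m$ \emph{significant} if
\[
\big\|\hat f_{(\tau-m,\tau]}-\hat f_{(\tau,\tau+m]}\big\|_1>2\rho_m .
\]
As in \cite{NOT}, we give priority to narrow intervals. Go through the significant pairs in order of increasing $m$, and keep a pair if the open interval $(\tau-m,\tau+m)$ is disjoint from those of the pairs already kept. Let $\tilde\eta_1<\dots<\tilde\eta_{\hat K}$ be the centres of the kept pairs, with $\tilde\eta_0=0$ and $\tilde\eta_{\hat K+1}=n$.

We then refit each location. Let $J_k$ be the set of integers in the middle third of $(\tilde\eta_{k-1},\tilde\eta_k]$, let $\hat\kappa_k=\|\hat f_{J_{k+1}}-\hat f_{J_k}\|_1$, and put
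\begin{equation}\label{eq:refit}
\hat\eta_k=\argmin_{\max J_k\le\tau\le\min J_{k+1}}\ \sum_{t=\max J_k+1}^{\tau}\Big(\mathbf 1_{\{Y_t>\hat f_{J_k}(X_t)\}}-\frac{\hat\kappa_k}{16M^2}\Big).
\end{equation}
If some $J_k$ is empty the refitting step is skipped.

\subsection{Theory}

Write $\delta_k=(\eta_k-\eta_{k-1})\wedge(\eta_{k+1}-\eta_k)$.

\begin{theorem}\label{thm:changes}
Grant Assumptions~\ref{as:density} and~\ref{as:class}. There is a constant $C_2$, depending only on $M$, such that if
\begin{equation}\label{eq:snr}
\kappa_k\ge C_2\{r(\delta_k)+\log(n)/\delta_k\}\qquad\text{for }k=1,\dots,K,
\end{equation}
then with probability at least $1-4n^{-2}$:
\begin{enumerate}[(i)]
\item $\hat K=K$, and
\item $|\hat\eta_k-\eta_k|\le384M^2\log(n)/\kappa_k$ for each $k=1,\dots,K$.
\end{enumerate}
\end{theorem}

Part (ii) is within a factor of order $\log n$ of the lower bound $1/\kappa_k$ of \cite{GCZ}. For a convex technology with spacings of order $n$, changes of fixed size are thus localized within $O(\log n)$ observations whenever $\log d=o(n)$. We next show that a condition like \eqref{eq:snr} is necessary.

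\begin{proposition}\label{prop:detection}
There are absolute constants $c,n_0>0$ for which the following holds. Let $M\ge2$, $n\ge n_0$, $d\ge\log n$ and $1\le\eta<n$. Put $\kappa=c\,r(n)$ if $\mathcal F=\FD$, and $\kappa=c/\log n$ if $\mathcal F=\RS$. Among the laws satisfying Assumptions~\ref{as:density} and~\ref{as:class}, let $\mathcal Q_0$ contain those with no change, and $\mathcal Q_1$ those with a single change, at $\eta$, of size at least $\kappa$. Then every test $\varphi$ satisfies
\[
\sup_{P\in\mathcal Q_0}P(\varphi=1)+\sup_{P\in\mathcal Q_1}P(\varphi=0)\ge1-n^{-1}.
\]
\end{proposition}

Suppose $d\ge\log n$ and the spacings are at least a fixed power of $n$. Then \eqref{eq:snr} is the detection boundary, up to constants, for $\FD$. It is also the boundary for $\RS$ when $\log d\le\delta_k^{1/2}$.

\section{Discussion}

We have found the minimax rates for frontier estimation with many inputs under three standard sets of axioms, and the resulting limits on detecting changes in technology. The estimation rates tend to zero in dimensions far beyond the reach of FDH and DEA, although the lower bounds show that they do so slowly.

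Several questions remain. First, \eqref{eq:estimator} searches a very large net, and we do not know whether an efficient algorithm attains $r(n)$. Second, Proposition~\ref{prop:detection} uses local changes and non-concave frontiers, so global shifts, or changes in a convex technology, may be detectable below the estimation rate. Finally, it would be useful to allow strongly dependent inputs, such as those generated by a few latent factors.

\begin{thebibliography}{99}\small
\bibitem{Austin} T. Austin. On the failure of concentration for the $\ell^\infty$-ball. \emph{Israel J. Math.} 211, 2016.
\bibitem{BCC} R. Banker, A. Charnes and W. Cooper. Some models for estimating technical and scale inefficiencies in data envelopment analysis. \emph{Management Sci.} 30, 1984.
\bibitem{NOT} R. Baranowski, Y. Chen and P. Fryzlewicz. Narrowest-over-threshold detection of multiple change points and change-point-like features. \emph{J. R. Stat. Soc. B} 81, 2019.
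\bibitem{BCOST} E. Blais, C. Canonne, I. Oliveira, R. Servedio and L.-Y. Tan. Learning circuits with few negations. \emph{APPROX/RANDOM}, 2015.
\bibitem{BKKKL} J. Bourgain, J. Kahn, G. Kalai, Y. Katznelson and N. Linial. The influence of variables in product spaces. \emph{Israel J. Math.} 77, 1992.
\bibitem{BT} N. Bshouty and C. Tamon. On the Fourier spectrum of monotone functions. \emph{J. ACM} 43, 1996.
\bibitem{CTZ} Y. Chen, M. Tsionas and V. Zelenyuk. LASSO+DEA for small and big wide data. \emph{Omega} 102, 2021.
\bibitem{DST} D. Deprins, L. Simar and H. Tulkens. Measuring labor-efficiency in post offices. In \emph{The Performance of Public Enterprises}, North-Holland, 1984.
\bibitem{FV} V. Feldman and J. Vondr\'ak. Optimal bounds on approximation of submodular and XOS functions by juntas. \emph{SIAM J. Comput.} 45, 2016.
\bibitem{Friedgut} E. Friedgut. Boolean functions with low average sensitivity depend on few coordinates. \emph{Combinatorica} 18, 1998.
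\bibitem{FK} E. Friedgut and G. Kalai. Every monotone graph property has a sharp threshold. \emph{Proc. Amer. Math. Soc.} 124, 1996.
\bibitem{GCZ} S. Gavioli-Akilagun, Y. Chen and F. Ziegelmann. Detecting changes in production frontiers. arXiv:2604.25651, 2026.
\bibitem{Hartigan} J. Hartigan. Estimation of a convex density contour in two dimensions. \emph{J. Amer. Statist. Assoc.} 82, 1987.
\bibitem{KKLMS} E. Kelman, G. Kindler, N. Lifshitz, D. Minzer and M. Safra. Towards a proof of the Fourier--entropy conjecture? \emph{Geom. Funct. Anal.} 30, 2020.
\bibitem{KST1} A. Korostelev, L. Simar and A. Tsybakov. Efficient estimation of monotone boundaries. \emph{Ann. Statist.} 23, 1995.
\bibitem{KST2} A. Korostelev, L. Simar and A. Tsybakov. On estimation of monotone and convex boundaries. \emph{Publ. Inst. Statist. Univ. Paris} 39, 1995.
\bibitem{Kunsch} R. Kunsch. The difficulty of Monte Carlo approximation of multivariate monotone functions. \emph{J. Approx. Theory} 241, 2019.
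\bibitem{LWZ} S. Lovett, K. Wu and J. Zhang. Decision list compression by mild random restrictions. \emph{STOC}, 2020.
\bibitem{Montanari} A. Montanari. Estimating random variables from random sparse observations. \emph{Eur. Trans. Telecommun.} 19, 2008.
\bibitem{OD} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem{RT} P. Raghavendra and N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. \emph{SODA}, 2012.
\bibitem{Talagrand} M. Talagrand. How much are increasing sets positively correlated? \emph{Combinatorica} 16, 1996.
\bibitem{Wilson} P. Wilson. Dimension reduction in nonparametric models of production. \emph{European J. Oper. Res.} 267, 2018.
\bibitem{ZY} Z. Zhang and R. Yeung. A non-Shannon-type conditional inequality of information quantities. \emph{IEEE Trans. Inform. Theory} 43, 1997.
\end{thebibliography}

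\newpage
\appendix
\begin{center}{\Large\bf SUPPLEMENTARY MATERIALS}\end{center}

\section{Proofs}

\subsection{Intermediate lemmas and their proofs}

All constants in this subsection are absolute. Norms on $\{0,1\}^N$ refer to the uniform measure. For $g:\{0,1\}^N\to[0,1]$, let $\hat g(S)$ be its Fourier--Walsh coefficients and $T(g)$ the set of coordinates on which it depends. Let $\partial_ig$ be $g$ minus its average over the $i$-th bit, and put
\[
I_i(g)=\|\partial_ig\|_2^2=\sum_{S\ni i}\hat g(S)^2,\quad
Q(g)=\sum_S|S|(|S|-1)\hat g(S)^2,\quad
\Lambda(g)=\sum_iI_i(g)\log_2(1+i).
\]
Note that $\sum_iI_i(g)\le V(g)=2\sum_i\|\partial_ig\|_1$. Call $g$ \emph{sorted} if $I_1(g)\ge I_2(g)\ge\cdots$, and let $g^\downarrow$ be a sorted function obtained from $g$ by permuting coordinates.

For an integer $u\ge0$, a \emph{$u$-dictionary} is a set of at most $2^{2^u}$ functions $\{0,1\}^N\to[0,1]$, each depending on at most $2^u$ coordinates. A \emph{random function} $G$ is a random element of a finite set of functions $\{0,1\}^N\to[0,1]$. Define
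\[
D_u(G)=\min_{\mathcal D}\E\min_{g\in\mathcal D}\|G-g\|_2^2,\qquad
\gamma(G)=\sum_{u\ge0}D_u(G),
\]
where $\mathcal D$ ranges over $u$-dictionaries. The sequence $D_u(G)$ is non-increasing, at most $1$, and eventually zero. One may think of $\gamma(G)$ as the logarithm of the description length of $G$, averaged over accuracies.

We record a summation rule. Let $\phi$ be an increasing sequence of non-negative integers and $\tau$ a non-negative integer random variable, and suppose $D_{\phi(u)}(G)\le\PP(\tau>u)+e_u$ for all $u$. Then
\begin{equation}\label{eq:sum}
\gamma(G)\le\phi(0)+\sum_u\{\phi(u+1)-\phi(u)\}D_{\phi(u)}(G)\le\E\phi(\tau)+\sum_u\{\phi(u+1)-\phi(u)\}e_u .
\end{equation}

\begin{lemma}\label{lem:crude}
(i) Every random function satisfies $\gamma(G)\le C(1+\E\Lambda(G))$. (ii) Every sorted $g$ satisfies $\Lambda(g)\le C(V(g)+Q(g))$.
\end{lemma}

\begin{proof}
(i) Put $w(S)=\sum_{i\in S}\log_2(1+i)$, so that $\Lambda(g)=\sum_Sw(S)\hat g(S)^2$. Since $\sum_S4^{-w(S)}\le\prod_{i\ge1}(1+(1+i)^{-2})\le2$, at most $2\cdot4^j$ sets have $w(S)\le j$. They all lie in $\{1,\dots,2^j\}$. Keep only their coefficients, round these to multiples of $4^{-j}$, and clip the resulting function to $[0,1]$. This takes at most $2\cdot4^j(2j+2)\le2^{3j+2}$ bits, so
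\[
D_{3j+2}(G)\le\E\sum_{w(S)>j}\hat G(S)^2+2\cdot4^{-j}.
\]
Now use $\gamma(G)\le2+3\sum_{j\ge0}D_{3j+2}(G)$.

(ii) Let $D=\sum_iI_i$ and $\bar Q=\sum_S|S|^2\hat g(S)^2\le Q+V$. As $g$ is sorted, $1+i\le2D/I_i$. Hence
\[
\Lambda\log2\le D\log(2D)+\sum_iI_i\log(1/I_i),
\]
and $D\log(2D)\le2D^2\le2\bar Q$ by Cauchy--Schwarz. For $h=\partial_ig\ne0$ put $a=\|h\|_2$ and $b=\|h\|_1$. Jensen's inequality under the density $h^2/a^2$, followed by the logarithmic Sobolev inequality \cite[Chapter 10]{OD}, gives
\[
a^2\log(a^2/b^2)\le\E[h^2\log(h^2/a^2)]\le2\sum_S|S|\hat h(S)^2 .
\]
Therefore $I_i\log(1/I_i)=a^2\log(a^2/b^2)+2a^2\log(b/a^2)\le2\sum_{S\ni i}|S|\hat g(S)^2+2b$. The sum over $i$ is at most $2\bar Q+V$.
\end{proof}

\begin{lemma}[Renaming]\label{lem:rename}
$\gamma(G)\le\gamma(G^\downarrow)+C\log\big(2+\gamma(G^\downarrow)+\E\Lambda(G)\big)$.
\end{lemma}

\begin{proof}
Fix $u$ and an optimal $u$-dictionary for $G^\downarrow$, and let $g'$ be its element closest to $G^\downarrow$. Undoing the permutation gives $g$ with $\|G-g\|_2=\|G^\downarrow-g'\|_2$. Call $i\in T(g)$ light if $I_i(G)<2^{-u}(u+1)^{-2}$, and let $\Pi$ average over the light coordinates. Since $\Pi$ is an orthogonal projection and $\|G-\Pi G\|_2^2\le\sum_{i\text{ light}}I_i(G)$,
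\[
\|G-\Pi g\|_2^2=\|G-\Pi G\|_2^2+\|\Pi(G-g)\|_2^2\le(u+1)^{-2}+\|G-g\|_2^2 .
\]
To specify $\Pi g$, give $g'$ using $2^u$ bits. For each coordinate of $g'$ give one bit saying whether it is light and, if it is not, its original index $i$. A prefix code (the Elias gamma code) gives $i$ in at most $3\log_2(1+i)$ bits. The indices thus take at most $3\Lambda(G)2^u(u+1)^2$ bits in total. By Markov's inequality $\Lambda(G)\le(u+1)^2\E\Lambda(G)$ except with probability $(u+1)^{-2}$. It follows that
\[
D_{\phi(u)}(G)\le D_u(G^\downarrow)+2(u+1)^{-2},\qquad
\phi(u)=u+\big\lceil\log_2(2+3\E\Lambda(G))+4\log_2(u+1)\big\rceil .
\]
Apply \eqref{eq:sum} with $\PP(\tau>u)=D_u(G^\downarrow)$, so that $\E\tau=\gamma(G^\downarrow)$. The increments of $\phi$ are bounded, and Jensen's inequality finishes the proof.
\end{proof}

The next lemma is an approximate version, for variances, of the conditional information inequality of \cite{ZY}.

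\begin{lemma}\label{lem:hilbert}
Let $Z\in[0,1]$, $\alpha$ and $\beta$ be random, let $\HH_0\subset\HH_1$ be $\sigma$-fields, and write $v(\cdot)=\E\Var(Z\mid\cdot)$. Suppose that for $i=0,1$ we have $|\E\Cov(a,b\mid\HH_i)|\le\varrho$ whenever $a,b\in[0,1]$ are measurable with respect to $(\alpha,\HH_i)$ and $(\beta,\HH_i)$ respectively. Then
\begin{align}
v(\HH_0)&\le v(\alpha,\HH_0)+v(\beta,\HH_0)+2\varrho,\label{eq:h1}\\
v(\HH_0)-v(\HH_1)&\le\{v(\alpha,\HH_0)-v(\alpha,\HH_1)\}+\{v(\beta,\HH_0)-v(\beta,\HH_1)\}+8\varrho.\label{eq:h2}
\end{align}
\end{lemma}

\begin{proof}
Put $a_i=\E[Z\mid\alpha,\HH_i]$, $b_i=\E[Z\mid\beta,\HH_i]$, $c_i=\E[Z\mid\HH_i]$ and $W_i=a_i+b_i-c_i$. Then
\[
e_i:=\E ZW_i=\E Z^2-v(\alpha,\HH_i)-v(\beta,\HH_i)+v(\HH_i),
\]
and $\E W_i^2=e_i+2\E\Cov(a_i,b_i\mid\HH_i)\le e_i+2\varrho$. Expanding $\E(Z-W_0)^2\ge0$ gives \eqref{eq:h1}. Next, $\E(Z-W_1)a_0=-\E\Cov(a_0,b_1\mid\HH_1)$, the symmetric identity holds for $b_0$, and $\E(Z-W_1)c_0=0$. Hence $\E W_0W_1\ge e_0-2\varrho$. Expanding $\E(W_0-W_1)^2\ge0$ now gives $e_0\le e_1+8\varrho$, which is \eqref{eq:h2}.
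\end{proof}

\begin{lemma}[Splitting]\label{lem:split}
Divide the coordinates into two groups and write points of the cube as $(x,y)$. Let $(X,Y)$ be uniform and independent of $G$, and put $G_1=G(\cdot,Y)$ and $G_2=G(X,\cdot)$. Then
\[
\gamma(G)\le\gamma(G_1)+\gamma(G_2)+C\log\big(2+\gamma(G_1)+\gamma(G_2)\big).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a description of $G$.} For each $s$ fix an optimal $s$-dictionary for $G_1$. After averaging over $y$, we may assume its elements are functions of $x$. Let $A_s(y)$ be its element closest to $G(\cdot,y)$. Define $B_t(x)$ from $G_2$ in the same way. Both depend on $G$.

For all $0\le s\le u$, take $\nu_{u,s}$ and $\nu'_{u,s}$ uniform on $\{0,\dots,2^{u-s}-1\}$, and uniform points $y_{u,s,j}$ and $x_{u,s,j}$ for $j\ge1$. All these are independent of each other and of $(G,X,Y)$. Call the collection $\omega$. Let $L_u$ be the list of all
\[
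A_s(y_{u',s,j})\quad(j\le\nu_{u',s}),\qquad B_s(x_{u',s,j})\quad(j\le\nu'_{u',s}),\qquad0\le s\le u'\le u,
\]
and let $T_u$ be the set of coordinates on which some listed function depends. Let $\HH_u$ be generated by $\omega$, $L_u$ and the coordinates of $(X,Y)$ in $T_u$. These $\sigma$-fields increase with $u$. Put $Z=G(X,Y)$ and $v_u=\E\Var(Z\mid\HH_u)$.

For fixed $\omega$, both $|T_u|$ and the number of bits needed to specify $L_u$ are at most $2\sum_{u'\le u}(u'+1)2^{u'}\le4(u+1)2^u$. Also $\E[Z\mid\HH_u]$ is a function of the coordinates in $T_u$, and this function is determined by $L_u$. Choosing the best $\omega$ for each $u$ gives
\begin{equation}\label{eq:describe}
D_{\phi(u)}(G)\le v_u,\qquad\phi(u)=u+2+\lceil\log_2(u+1)\rceil .
\end{equation}

\emph{Step 2: near independence.} Put $\alpha_s=(A_s(Y),X_{T(A_s(Y))})$ and $\beta_t=(B_t(X),Y_{T(B_t(X))})$. We claim that for $s,t\le u$, and $a,b\in[0,1]$ measurable with respect to $(\alpha_s,\HH_u)$ and $(\beta_t,\HH_u)$,
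\begin{equation}\label{eq:cov}
\E|\Cov(a,b\mid\HH_u)|\le6\sqrt q,\qquad q=2^{s+t-u}.
\end{equation}
The proof uses the pinning argument of \cite{Montanari,RT}. Write $A=A_s(Y)$ and $B=B_t(X)$, and let $\mathsf H$ and $\mathsf I$ denote entropy and mutual information.

Let $\tilde\alpha,\tilde\beta$ be obtained from $\alpha_s,\beta_t$ by keeping $A,B$ and replacing the recorded bits outside $T_u$ with fresh fair bits. Freeze $G$, $\omega$ and the coordinates in $T_u$. Then $X$ and $Y$ are independent, $A$ is a function of $Y$, and $B$ is a function of $X$. For dictionary elements $g,g'$ we therefore have
\[
\PP\big(\alpha_s=(g,\xi),\ \beta_t=(g',\xi')\big)=\PP(B=g',X_{T(g)}=\xi)\,\PP(A=g,Y_{T(g')}=\xi').
\]
The corresponding probability for $(\tilde\alpha,\tilde\beta)$ is the product of the four marginal probabilities. The Kullback--Leibler divergence between the two laws is thus
\[
\sum_g\PP(A=g)\,\mathsf I(B;X_{T(g)})+\sum_{g'}\PP(B=g')\,\mathsf I(A;Y_{T(g')}).
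\]
In the first sum, one factor depends on the frozen coordinates of $Y$ and the other on those of $X$. Averaging over them, with $G$ and $\omega$ still frozen, gives $\sum_g\PP(A_s(Y)=g)\,\mathsf I(B;X_{T(g)}\mid X_{T_u})$. The expectation of this is unchanged if $Y$ is replaced by the first unused point $y_{u,s,\nu+1}$, where $\nu=\nu_{u,s}$. Let $T^{(j)}$ be $T_u$ with $\nu$ set to $j$, and let $h(j)=\mathsf H(B\mid X_{T^{(j)}})\in[0,2^t]$. The expectation then equals $\E[h(\nu)-h(\nu+1)]$. Since $\nu$ is uniform on $2^{u-s}$ consecutive values and independent of the function $h$, this telescopes to at most $q$. The second sum is symmetric. By Pinsker's inequality, the conditional laws of $(\alpha_s,\beta_t)$ and $(\tilde\alpha,\tilde\beta)$ given $\HH_u$ are within $\sqrt q$ in expected total variation.

Given $\HH_u$, the variables $G,X,Y$ are independent. The chain rule therefore gives
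\[
\mathsf I(A;B\mid\HH_u)\le\mathsf I(A,Y;B,X\mid\HH_u)=\mathsf I(A;B\mid X,Y,\omega,L_u).
\]
Here $X$ may be replaced by the first unused point $x_{u,t,\nu'+1}$, where $\nu'=\nu'_{u,t}$. Let $L^{(j)}$ be $L_u$ with $\nu'$ set to $j$, and let $h'(j)=\mathsf H(A\mid L^{(j)})\in[0,2^s]$, computed with $Y$ and $\omega$ frozen. The right side equals $\E[h'(\nu')-h'(\nu'+1)]\le q$. So, at a further cost $\sqrt q$ in expected total variation, $A$ and $B$ can be made conditionally independent given $\HH_u$, and then so are $\tilde\alpha$ and $\tilde\beta$. The covariance of two $[0,1]$-valued variables changes by at most three times the total variation distance. This proves \eqref{eq:cov}.

\emph{Step 3: summation.} The value of $A_s(Y)$ at $X$ is a function of $\alpha_s$, so $v(\alpha_s,\HH_u)\le D_s(G_1)$ for all $u$. The increments $\Delta^\alpha_{u,s}=v(\alpha_s,\HH_u)-v(\alpha_s,\HH_{u+1})$ are therefore non-negative, with $\sum_u\Delta^\alpha_{u,s}\le D_s(G_1)$. Likewise $\sum_u\Delta^\beta_{u,t}\le D_t(G_2)$. Taking $s,t$ with $D_s(G_1)=D_t(G_2)=0$ in \eqref{eq:h1} and \eqref{eq:cov} shows that $v_u\to0$.

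Put $\Delta_u=v_u-v_{u+1}$ and $m(u)=0\vee(u-\lceil6\log_2(u+1)\rceil)$. For each of the $m(u)$ pairs $s,t\ge0$ with $s+t=m(u)-1$, inequalities \eqref{eq:h2} and \eqref{eq:cov} give
\[
\Delta_u\le\Delta^\alpha_{u,s}+\Delta^\beta_{u,t}+48(u+1)^{-3}.
\]
For a given $u$, each $s$ and each $t$ occurs at most once. Summing over the pairs and over $u$,
\[
\sum_um(u)\Delta_u\le\gamma(G_1)+\gamma(G_2)+C .
\]
Apply \eqref{eq:sum} to \eqref{eq:describe} with $\PP(\tau>u)=v_u$ to get $\gamma(G)\le\phi(0)+\sum_u\phi(u+1)\Delta_u$. Finally $\phi(u+1)\le m(u)+C\log(2+m(u))$ and $\sum_u\Delta_u\le1$, so Jensen's inequality gives the result.
\end{proof}

\begin{lemma}\label{lem:induction}
Let $j\ge0$ be an integer. If $G$ is a sorted random function with $\E V(G)\le2^j$ and $\E Q(G)\le4^j$, then $\gamma(G)\le C2^j$.
\end{lemma}

\begin{proof}
Let $\Gamma_j$ be the supremum of $\gamma(G)$ over all such $G$ and all $N$. By Lemma~\ref{lem:crude}, $\E\Lambda(G)\le C4^j$ and $\Gamma_j\le C4^j$.

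Let $j\ge1$. For a set $U$ of coordinates, let $G_U$ be obtained from $G$ by fixing the coordinates outside $U$ to uniform random values, and regard it as a function on the whole cube. Let $G'$ be $G_U$ for a uniformly random $U$. For $S\subset U$ we have $\E\hat G_U(S)^2=\sum_{S':S'\cap U=S}\E\hat G(S')^2$. A given coordinate lies in the random set $U$ with probability $1/2$, and a given pair with probability $1/4$. Hence
\[
\E V(G')\le2^{j-1},\qquad\E Q(G')\le4^{j-1},\qquad\E\Lambda(G')\le C4^j .
\]
Sorting does not change $V$ or $Q$, so Lemma~\ref{lem:rename} gives $\gamma(G')\le\Gamma_{j-1}+Cj$.

The optimal dictionaries for $G'$ may be used for every $G_U$, so the average of $\gamma(G_U)$ over $U$ is at most $\gamma(G')$. Apply Lemma~\ref{lem:split} to $U$ and its complement, and average over $U$ using Jensen's inequality:
\[
\gamma(G)\le2\gamma(G')+C\log(2+2\gamma(G'))\le2\Gamma_{j-1}+Cj .
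\]
Thus $2^{-j}\Gamma_j\le\Gamma_0+C\sum_{i\ge1}i2^{-i}$.
\end{proof}

The last lemma supplies the frontiers used in both lower bounds. Put $r_*=r(n)$ for $\FD$ and $r_*=1/\log n$ for $\RS$.

\begin{lemma}\label{lem:cells}
Let $n$ be large, $d\ge\log n$ and $\mathcal F\in\{\FD,\RS\}$. There are $f^-\le f^+$ and disjoint cells $E_1,\dots,E_N\subset\X$, with $f^-=f^+$ on the rest of $\X$, such that:
\begin{enumerate}[(i)]
\item $\int(f^+-f^-)\ge cr_*$ and $\sum_j\mes(E_j)^2\le n^{-4}$;
\item for each $\theta\in\{0,1\}^N$ some $f_\theta\in\mathcal F$ equals $f^-+\sum_j\theta_j(f^+-f^-)\mathbf 1_{E_j}$ on $\X$;
\item in the case $\RS$, for each $\theta$ there is also a member of $\CV$ which, on each $E_j$, equals $f^-$ if $\theta_j=0$ and is at least $f^+$ if $\theta_j=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $z_i=x_i-1$. Any non-decreasing function on $\X$ extends to one on $\mathbb R_+^d$.

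\emph{$\FD$ with $d\ge72\log n$.} We use a continuous version of the random monotone functions of \cite{Talagrand}. Put $\beta=36\log(n)/d\le1/2$ and $N=n^{36}=e^{\beta d}$. Let $a_1,\dots,a_N\in[0,1]^d$ have independent coordinates with distribution function $w\mapsto w^\beta$, and let $O_j=\{z\ge a_j\}$. Set $f_\theta=2$ if $z$ lies in at least two of the $O_j$, or in some $O_j$ with $\theta_j=1$, and set $f_\theta=1$ otherwise. This is non-decreasing, and (ii) holds with $E_j$ the set of points lying in $O_j$ alone.

We have $\PP(z\in O_j)=e^{-\beta S}$, where $S=-\sum_i\log z_i$. If $d\le S\le d+1/\beta$, this probability is between $1/(eN)$ and $1/N$, so $z$ lies in exactly one $O_j$ with probability at least $e^{-2}$. For uniform $z$ the variable $S$ has the Gamma$(d)$ density, which is at least $c/\sqrt d$ on $[d,d+\sqrt d]$. Hence $\E\int(f^+-f^-)\ge cr_*$. Moreover
\[
\E\sum_j\mes(E_j)^2\le N\{(1+\beta)(1+\beta/2)\}^{-d}\le Ne^{-7\beta d/6}=n^{-6}.
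\]
Some realization thus has $\int(f^+-f^-)-n^4\sum_j\mes(E_j)^2\ge cr_*/2$. As the integral is at most $1$, (i) follows.

\emph{$\FD$ with $\log n\le d<72\log n$.} Divide $\X$ into $55^d\ge n^4$ equal cubes, indexed by $j\in\{0,\dots,54\}^d$. On cube $j$ let $f_\theta$ be $1+d^{-1/2}(\sum_ij_i-27d+\theta_j)$, clipped to $[1,2]$. This is non-decreasing. By the central limit theorem, $f^+-f^-=d^{-1/2}\ge cr_*$ on a set of measure at least $c$.

\emph{$\RS$.} Use only the first $k=\lceil\log n\rceil$ inputs. For $a\in[0,1]^k$ put
\[
\ell_a(x)=1+\frac1{2k}\sum_{i\le k}\{a_i^2+2(1-a_i)z_i\},\qquad b=\min_a\ell_a .
\]
Each $\ell_a$ is affine, non-decreasing and non-negative on $\mathbb R_+^d$. On $\X$ it lies in $[1,2]$ and equals $b+\|z-a\|_2^2/(2k)$. Draw $N=600^k$ independent uniform points $a_j$. Let $f^-$ and $\ell_{(2)}$ be the pointwise smallest and second smallest of the $\ell_{a_j}$. With $\rho=\sqrt k/300$, set
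\[
f^+=f^-\vee\big(\ell_{(2)}\wedge\{b+\rho^2/(2k)\}\big),\qquad E_j=\{x\in\X:\ell_{a_j}(x)<f^+(x)\}.
\]
The cells are disjoint because $f^+\le\ell_{(2)}$. Monotonicity and non-increasing returns are preserved by maxima and minima, so $f_\theta=\min_j(\ell_{a_j}\vee\theta_jf^+)$ satisfies (ii). The function $2\wedge\min_{j:\theta_j=0}\ell_{a_j}$ satisfies (iii).

A ball of radius $w$ in $\mathbb R^k$ has volume at most $(5w/\sqrt k)^k$. On $E_j$ we have $\|z-a_j\|_2<\rho$, so $\mes(E_j)\le60^{-k}\le n^{-4}$. Now fix $z$, and choose $w$ so that the ball of radius $w$ about $z$ meets $[0,1]^k$ in measure $1/N$. The volume bound gives $w\ge\sqrt k/3000$. Comparison with a cube of side $1/600$ having a corner at $z$ gives $w\le\rho/2$. By convexity of $[0,1]^k$, the ball of radius $(1+1/k)w$ meets it in measure at most $e/N$. So with probability at least $(1-e/N)^{N-1}\ge c$, one $a_j$ lies in the smaller ball and all others lie outside the larger. In that case $f^+-f^-\ge w^2/k^2\ge c/k$ at $z$. Hence some realization satisfies (i).
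\end{proof}

\subsection{Proofs of the main results}

\subsubsection{Proof of Theorem~\ref{thm:entropy}}

\begin{proof}
Let $q\le3/\varepsilon$ be the least odd integer with $q\ge1/\varepsilon$. For $f\in\mathcal P$, let $F_f$ be the sum modulo $2$ of $q$ copies of $f$ on disjoint sets of variables. Then $V(F_f)\le qk$. If $f$ and $f'$ differ on a fraction $p\ge\varepsilon$, then
\[
\|F_f-F_{f'}\|_2^2=\{1-(1-2p)^q\}/2\ge(1-e^{-2})/2>0.6^2 .
\]
Put $t=1/(100qk)$ and define $g_f$ by $\hat g_f(S)=e^{-t|S|}\hat F_f(S)$. This is an average of translates of $F_f$, so it takes values in $[0,1]$ and $V(g_f)\le qk$. Also $Q(g_f)\le t^{-2}$ and $\|F_f-g_f\|_2^2\le t\sum_S|S|\hat F_f(S)^2\le0.1^2$.

Let $G=g_f$ with $f$ uniform on $\mathcal P$. Lemma~\ref{lem:induction} gives $\gamma(G^\downarrow)\le Cqk$. Since $(u+1)D_u\le\gamma$, there is $u\le Cqk$ with $D_u(G^\downarrow)\le1/200$. By Markov's inequality, for at least half of the $f\in\mathcal P$ the function $g_f^\downarrow$ is within $0.1$ of an optimal $u$-dictionary. For these $f$, the function $F_f$ is within $0.2$ of a dictionary element with permuted coordinates. There are at most $2^{2^u}(qN)^{2^u}$ such permuted elements, and each serves at most one $f$. Hence $\log|\mathcal P|\le\log2+2^u\log(2qN)\le e^{Ck/\varepsilon}\log(2N)$.
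\end{proof}

\subsubsection{Proof of Corollary~\ref{cor:nets}}

\begin{proof}
We use the binary encoding of \cite{BKKKL}. For $z\in[0,1]^{d+1}$ let $F_f(z)=\mathbf 1_{\{1+z_{d+1}\le f(1+z_1,\dots,1+z_d)\}}$, so that $\|F_f-F_g\|_1=\|f-g\|_1$. Let $b=\lceil\log_2(4(d+1)/\varepsilon)\rceil$, and let $\bar F_f$ be $F_f$ evaluated after rounding every coordinate down to $b$ binary digits. Since $F_f$ is monotone in each coordinate, rounding one coordinate at a time gives $\|F_f-\bar F_f\|_1\le(d+1)2^{-b}\le\varepsilon/4$. An $\varepsilon$-separated set of frontiers thus yields an $\varepsilon/2$-separated set of Boolean functions of $b(d+1)$ bits. A maximal separated set is a net. By Theorem~\ref{thm:entropy} it therefore suffices to prove $V(\bar F_f)\le C\sqrt d$ on $\FD$ and $V(\bar F_f)\le C$ on $\RS$.

On a line in direction $i\le d$, the function $\bar F_f$ is almost everywhere $\mathbf 1_{\{z_i\ge\tau_i\}}$ for some $\tau_i\in[0,1]$. Flipping the $l$-th digit of $z_i$ changes it with probability at most $2(\tau_i\wedge(1-\tau_i)\wedge2^{-l})$. The sum over $l$ is at most $Cw(\tau_i)$, where $w(\tau)=\{\tau(1-\tau)\}^{3/4}$. The digits of $z_{d+1}$ likewise contribute at most $2$. Thus $V(\bar F_f)\le2+C\sum_{i\le d}\E w(\tau_i)$.

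The derivative $w'$ is square integrable with mean zero, and $w(\tau)=-\int_\tau^1w'$. By Cauchy--Schwarz and independence,
\[
\sum_{i\le d}\E w(\tau_i)=-\E\Big[\bar F_f(z)\sum_{i\le d}w'(z_i)\Big]\le\sqrt d\,\|w'\|_2 .
\]

Now let $f\in\RS$. For $x,x'\in\X$ we have $x'\le(1+\|x-x'\|_\infty)x$, and hence $|f(x)-f(x')|\le2\|x-x'\|_\infty$. The partial derivatives of $f$ therefore sum to at most $2$ almost everywhere. If $o_i$ is the increase of $f$ along the line in direction $i$, it follows that $\sum_i\E o_i\le2$. We have $w(\tau_i)\ne0$ only if the rounded output level lies in the range of $f$ on the rounded line. This has probability at most $\E o_i+5\cdot2^{-b}$. So $\sum_i\E w(\tau_i)\le2+5d2^{-b}\le7$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:estimation}}

\begin{proof}
Below the frontier, the density of $(X_t,Y_t)$ lies in $[1/(2M^2),M^2]$. For $g\ge0$ this gives
\begin{equation}\label{eq:exceed}
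\frac1{2M^2}\int(f-g)_+\le\PP(Y_t>g(X_t))\le M^2\int(f-g)_+ .
\end{equation}
If $S$ is a sum of independent indicators, Markov's inequality for $e^{S}$ and $e^{-S}$ gives
\begin{equation}\label{eq:chernoff}
\PP\big(\tfrac12\E S-\ell\le S\le2\E S+\ell\big)\ge1-2e^{-\ell}.
\end{equation}
Apply this to the count in \eqref{eq:estimator} for every $g\in\mathcal N_m$, with $\ell=\log|\mathcal N_m|+\zeta$. Write $\mathcal C(g)$ for the criterion. With probability at least $1-2e^{-\zeta}$, all $g\in\mathcal N_m$ satisfy
\[
\|g-f\|_1-\frac{8M^2\ell}m\le\mathcal C(g)-\int f\le(1+16M^4)\|g-f\|_1+\frac{8M^2\ell}m,
\]
where we used $\int(g-f)+2\int(f-g)_+=\|g-f\|_1$. Comparing $\hat f_J$ with an element of the net within $\varepsilon$ of $f$ gives $\|\hat f_J-f\|_1\le17M^4(\varepsilon+\ell/m)$.

It remains to check that $\varepsilon+m^{-1}\log|\mathcal N_m|\le Cr(m)$. If $r(m)\ge c$, compare with the one-point net for $\varepsilon=1$. Otherwise take $\varepsilon$ to be a large multiple of $r(m)$ in Corollary~\ref{cor:nets}. The log-cardinality is then at most $(e+m)^{1/2}$ for $\FD$, and at most $(e+m/\log(2d))^{1/2}\log(2d)$ for the other classes. Both are at most $Cm\,r(m)$. Integrating over $\zeta$ gives the bound in expectation.
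\end{proof}

\subsubsection{Proof of Proposition~\ref{prop:estimation}}

\begin{proof}
Each observation has divergence at most $\log2$ from the uniform law on $\X\times[0,2]$. Under any prior, the mutual information between the frontier and the data is therefore at most $n\log2$.

Take $\theta$ uniform in Lemma~\ref{lem:cells}, using the functions in (ii) for $\FD$ and those in (iii) for $\CV\subset\RS$. The $\theta_j$ are independent, so all but at most $7n$ of them have mutual information at most $0.1$ with the data. By Fano's inequality, any guess of such a $\theta_j$ is wrong with probability at least $1/4$. For $x\in E_j$, consider the guess obtained by comparing $\hat f(x)$ with $(f^-(x)+f^+(x))/2$. It shows that the expected error at $x$ is at least $(f^+(x)-f^-(x))/8$. The excluded cells have total measure at most $(7n\cdot n^{-4})^{1/2}$. The risk is thus at least $cr_*$. This settles $\FD$, and also the other classes when $\log(2d)\le\sqrt n$.

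Now let $\log(2d)>\sqrt n$. Put $k=\lceil\log\{12(e+n/\log(2d))\}\rceil$ and $\lambda=e^{-2}$. Form $m=\lfloor d/k\rfloor$ disjoint groups of $k$ inputs, with group averages $\bar x_j$. For uniform $x$ let $p=\PP(\bar x_j<1+\lambda)$. Comparison with a cube and a simplex gives $e^{-2k}\le p\le(\lambda k)^k/k!\le e^{-k}$. By scaling, $\PP(\bar x_j<1+\lambda-\lambda/(2k))\ge(1-1/(2k))^kp\ge p/2$.

Let $N=\lceil1/p\rceil$, which is at most polynomial in $n$. Greedy selection gives a family of $N$-subsets of $\{1,\dots,m\}$ with $|U\setminus U'|\ge N/2$ for distinct members. For large $n$ its cardinality is at least
\[
\binom mN\big/\big(2^Nm^{N/2}\big)\ge\big(\sqrt m/(2N)\big)^N\ge(2d)^{N/4}\ge e^{3n}.
\]
The functions $f_U=(1+\lambda)\wedge\min_{j\in U}\bar x_j$ belong to $\CV$. By independence of the groups, $f_{U'}-f_U\ge\lambda/(2k)$ on a set of measure at least $(1-p)^N\{1-(1-p/2)^{N/2}\}\ge c$. So the family is $c/k$-separated in $L_1$, and Fano's inequality gives risk at least $c/k\ge c\,r(n)$.
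\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:changes}}

\begin{proof}[Proof: part (i)]
By Theorem~\ref{thm:estimation} and a union bound, with probability at least $1-2n^{-2}$ the estimate on every change-free interval $J$ has error at most $\rho_{|J|}$. On this event the interval $(\tau-m,\tau+m)$ of every significant pair contains a change point. The kept intervals are disjoint, so $\hat K\le K$.

Put $m_k=\lfloor\delta_k/10\rfloor$. Since $\kappa_k\le1$, a large $C_2$ in \eqref{eq:snr} forces $\delta_k\ge20$. As $r(m)\le Cr(\delta_k)$ for $m\ge\delta_k/20$, it also gives
\begin{equation}\label{eq:small}
\rho_m\le\kappa_k/(128M^4)\qquad\text{for all }m\ge m_k .
\end{equation}
Hence $(\eta_k,m_k)$ is significant. Some kept pair with $m\le m_k$ therefore has an interval meeting $(\eta_k-m_k,\eta_k+m_k)$. That interval lies within $3m_k<\delta_k$ of $\eta_k$, so the only change point it can contain is $\eta_k$. Thus $\hat K=K$ and $|\tilde\eta_k-\eta_k|\le\delta_k/10$.
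\end{proof}

\begin{proof}[Proof: part (ii)]
By part (i), each $J_k$ lies in $(\eta_{k-1},\eta_k]$ and has at least $(\eta_k-\eta_{k-1})/5$ elements. By \eqref{eq:small}, both $\hat f_{J_k}$ and $\hat f_{J_{k+1}}$ have error at most $\kappa_k/(128M^4)$. In particular the constant subtracted in \eqref{eq:refit} lies between $\kappa_k/(32M^2)$ and $\kappa_k/(8M^2)$.

For each pair of disjoint intervals $J,J'$, condition on the data in $J$ and apply \eqref{eq:chernoff} with $\ell=6\log n$ to $\sum_{t\in J'}\mathbf 1_{\{Y_t>\hat f_J(X_t)\}}$. All these bounds hold together with probability at least $1-2n^{-2}$, so they may be used with $J=J_k$. By \eqref{eq:exceed}, an observation in the search range exceeds $\hat f_{J_k}$ with probability at most $\kappa_k/(128M^2)$ before the change, and at least $3\kappa_k/(8M^2)$ after it. Hence the objective in \eqref{eq:refit} at $\eta_k\pm j$ exceeds its value at $\eta_k$ by at least $j\kappa_k/(64M^2)-6\log n$. This is positive for $j>384M^2\log(n)/\kappa_k$.
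\end{proof}

\subsubsection{Proof of Proposition~\ref{prop:detection}}

\begin{proof}
Use Lemma~\ref{lem:cells} and uniform inputs. Under $P_0$ the frontier is $f^+$ throughout. For $t>\eta$ the score $R_t$ is uniform. For $t\le\eta$ its law given $X_t=x$ is the equal mixture of the uniform laws on $[0,1]$ and $[0,f^-(x)/f^+(x)]$. This density lies in $[1/2,3/2]$, so $P_0\in\mathcal Q_0$.

Under $P_\theta$ all scores are uniform, and the frontier changes from $f_\theta$ to $f^+$ at $\eta$. Let $\bar P$ be the average of $P_\theta$ over uniform $\theta$. Given inputs no two of which share a cell, the outputs have the same law under $P_0$ and $\bar P$. The total variation distance is therefore at most $\binom n2\sum_j\mes(E_j)^2\le n^{-2}$.

The size $\int(f^+-f_\theta)$ has mean at least $cr_*$ and variance at most $n^{-4}$. For a small enough constant in $\kappa$ and large $n$, Chebyshev's inequality gives $P_\theta\in\mathcal Q_1$ except with probability $n^{-2}$. The two error probabilities thus sum to at least $1-2n^{-2}\ge1-n^{-1}$.
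\end{proof}

\end{document}
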